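\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}

\title{Topological sliceness of knots is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot is topologically slice if it bounds a locally flat disk in the 4-ball. We show that deciding this property is PSPACE-hard for knots given in a triangulated 3-sphere, and coNP-hard for knots given by diagrams. Both statements hold already for knots with Alexander polynomial $2t^2-5t+2$. In particular sliceness has no certificates of polynomial size unless NP $=$ coNP. The proof turns word problems in groups of slice disks into sliceness problems.
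\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is called {\em slice} in this paper if it bounds a locally flat disk in $B^4$. Whether a knot bounds a disk in $S^3$ can be certified efficiently, whatever the answer: unknot recognition is in NP by Hass--Lagarias--Pippenger \cite{HLP} and in coNP by Lackenby \cite{Lackenby}. It is natural to ask if the same is true one dimension higher. The closest published lower bound that we know concerns links. De Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} show that computing the 4-ball Euler characteristic of a link is NP-hard, using links with many components. For hardness and undecidability results about closed 4-manifolds see Burke \cite{Burke} and Macmanus--Vankov \cite{MV}.

For some Alexander polynomials the problem is trivial. The polynomial of a slice knot has the form $\delta(t)\delta(t^{-1})$ (Fox--Milnor \cite{FoxMilnor}), and every knot with polynomial 1 is slice (Freedman, see \cite{FQ}). The simplest remaining case is $2t^2-5t+2$, for which Friedl and Teichner \cite{FT} gave a sufficient condition. Here is a well known example with this polynomial. The knot $9_{46}$ has a Seifert surface with two bands. Cutting one of them gives a ribbon disk with group
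$$G=\langle t,b\ |\ tbt^{-1}=b^2\rangle.$$
The circle around the band that was cut is trivial in $G$, and the circle around the other band is not. If we tie a knot $J$ into the first band, the result is still slice. If we tie $J$ into both bands, and $J$ has large signatures, it is not. Invariants of this kind go back to Casson and Gordon \cite{CG}. So in this example sliceness records whether a certain element of $G$ is trivial.

We show that the same happens for a large class of disk groups. Given such a group and an element $z$ of it, we construct a knot that is slice if $z=1$, and is not slice if $z$ survives in some poly-(torsion-free abelian) quotient. The first half is an application of a theorem of Cochran, Friedl and Teichner \cite{CFT}. The second uses the $L^2$-signatures of Cochran, Orr and Teichner \cite{COT}, in the way Cochran, Harvey and Leidy \cite{CHL} use them for iterated satellites. The new point is that we control an arbitrary slice disk along the whole derived series at once. Cha's linear bound \cite{Cha} on these signatures keeps the knots small.

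We also need groups in which the question $z=1$ is hard. We get them by iterating the relation $tbt^{-1}=b^2$. That such groups do arithmetic with towers of exponents, and that divisibility is the delicate operation, is known from the work of Myasnikov--Ushakov--Won \cite{MUW} and Diekert--Myasnikov--Wei\ss\ \cite{DMW}. Our way of writing quantified Boolean formulas as divisibility questions combines Plaisted's encoding of truth assignments by divisors \cite{Plaisted} with the idea behind Ladner's theorem on modal logic \cite{Ladner}.

The outcome is Theorem \ref{thm:main}: sliceness is PSPACE-hard for triangulated knots and coNP-hard for knot diagrams. We do not determine whether sliceness is decidable, and we do not treat smooth sliceness.

\section{Groups defined by commutators}

We write $[a,c]=aca^{-1}c^{-1}$. The {\em rational derived series} of a group $G$ is given by $G^{(0)}=G$ and $G^{(k+1)}=\ker(G^{(k)}\to H_1(G^{(k)};\Q))$. It is respected by homomorphisms. A group is {\em PTFA} if it has a finite normal series with torsion-free abelian factors. The quotients $G/G^{(k)}$ are PTFA, and a PTFA group $\Gamma$ has $\Gamma^{(k)}=1$ for large $k$. So an element that survives in a PTFA image of $G$ lies outside some $G^{(k)}$.

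\begin{defn} A {\em commutator presentation} is a presentation
$$P=\langle t,z_1,\dots,z_n\ |\ r_1,\dots,r_n\rangle,\qquad r_j=z_j^{-1}[a_j,c_j],$$
in which each $z_j$ is declared {\em explicit} or {\em implicit}, such that
\begin{enumerate}
\item $a_j$ is a word in $t$ and the explicit generators that precede $z_j$;
\item if $z_j$ is explicit, then $c_j$ is a word in $t,z_1,\dots,z_{j-1}$;
\item if $z_j$ is implicit, then $c_j=z_j$;
\item $z_n$ is explicit and $a_n=t$.
\end{enumerate}
We denote the group by $G(P)$ and call $z_n$ the {\em test element}. The {\em size} of $P$ is the total length of the relators.
\end{defn}

An explicit generator is an abbreviation. For an implicit generator the relation says $a_jz_ja_j^{-1}=z_j^2$. We give $t$ {\em weight} 1, and we give $z_j$ twice the sum of the weights of the letters of $a_j$. The weight of $P$ is the largest weight of a generator.

\begin{example} The presentation $\langle t,b,z\ |\ b=[t,b],\ z=[t,b]\rangle$, with $b$ implicit and $z$ explicit, has weight 2. It defines the group of the introduction, and the test element equals $b$.
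\end{example}

A {\em labeled oriented tree} (LOT) is a finite tree whose edges are oriented and labeled by words in the vertices. Its group has the vertices as generators, and a relation $y=wxw^{-1}$ for each edge from $x$ to $y$ with label $w$.

\begin{lemma}\label{lem:lot} From a commutator presentation $P$ one can construct, in time polynomial in its size and weight, a LOT with group $G(P)$ and with vertices $t,t'$ such that $z_n=t(t')^{-1}$.
\end{lemma}

\begin{proof} We start with the vertex $t$ and assign to each generator $z$ a word $\hat z$ in the vertices, of length the weight of $z$. Put $\hat t=t$. Suppose the generators preceding $z_j$ have been treated, and let $\hat a_j=y_1^{\epsilon_1}\cdots y_l^{\epsilon_l}$ be the word obtained from $a_j$ by substitution. Add new vertices $y_1',\dots,y_l'$ and put
$$\hat z_j=\hat a_j\,\big((y_1')^{\epsilon_1}\cdots (y_l')^{\epsilon_l}\big)^{-1}.$$
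Now $\hat c_j$ is defined, in the implicit case as well. Join $y_i$ to $y_i'$ by an edge labeled $\hat c_j$. The graph remains a tree. Introduce the generator $z_j=\hat z_j$ and use the new relations $y_i'=c_jy_ic_j^{-1}$ to eliminate the $y_i'$. What is left is the relation $z_j=a_j\cdot c_ja_j^{-1}c_j^{-1}$. The last claim holds because $a_n=t$.
\end{proof}

\section{Presentations with a hard test element}

Put $f(x)=2^x-1$.

\begin{defn} A {\em ladder} of height $h$ consists of rows $X_0,\dots,X_h$ of positive integers and the following data. Call $f(x_1)\cdots f(x_l)$ a {\em $k$-product} if all $x_i$ lie in $X_k$. We are given
\begin{enumerate}
\item a $k$-product $D_k$ for each $k\le h$;
\item for each $k<h$ and $x\in X_{k+1}$, a $k$-product $N_x$ such that $x=N_x/D_k$;
\item an $h$-product $N$.
\end{enumerate}
The {\em value} of the ladder is the rational number $N/D_h$. The row $X_0$ is written in unary. All other numbers are recorded only by their lists of factors.
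\end{defn}

We consider quantified Boolean formulas $\Phi=Q_1y_1\cdots Q_sy_s\,\varphi$, where $s\ge1$ and $\varphi$ is a conjunction of clauses with one to three literals. Deciding their truth is PSPACE-complete \cite{SM}. It is NP-complete if all quantifiers are existential.

\begin{prop}\label{prop:ladder} From $\Phi$ one can construct in polynomial time a ladder whose value is an integer if and only if $\Phi$ is false. If all quantifiers are existential, the ladder has height 2.
\end{prop}

\begin{proof} For an odd prime $q$ let $o(q)>1$ be the order of 2 modulo $q$. Then $q$ divides $f(x)$ if and only if $o(q)$ divides $x$.

\smallskip\noindent 1) {\em The moduli.} Choose distinct primes $p_0,\dots,p_s$ in an interval $(L,2L)$, where $L\ge2$ is bounded by a polynomial in $s$. Put
$$m_{-1}=p_0\cdots p_s,\qquad m_0=f(p_0)\cdots f(p_s),\qquad m_{k+1}=f(m_k^3)\quad(k\ge0).$$
These numbers are odd, and the $f(p_i)$ are pairwise coprime. We claim that consecutive $m_k$ are coprime. A prime $q$ dividing $f(p_i)$ satisfies $q\equiv1 \bmod 2p_i$, so $q>2L$. This settles $m_{-1}$ and $m_0$. If $k\ge 0$ and $q$ divides both $m_k$ and $m_{k+1}$, then $o(q)$ divides both $m_{k-1}^3$ and $m_k^3$, which is impossible by induction.

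\smallskip\noindent 2) {\em Points and predicates.} A {\em point} of level $k$ is a prime dividing $m_k$. A {\em predicate} of level $k$ is a divisor $A$ of $m_k$ that is coprime to $\bar A=m_k/A$. A {\em clause} is a product of one, two or three predicates of the same level. A clause {\em holds} at a point $p$ if $p$ divides it. In that case it is divisible by the full power of $p$ in $m_k$. Thus products are disjunctions, $\bar A$ is the negation of $A$, and $m_k$ holds everywhere.

If $c$ is a clause of level $k$, then $f(c)$ is a predicate of level $k+1$. Indeed $c$ divides $m_k^3$, so $f(c)$ divides $m_{k+1}$. The cofactor is congruent to $m_k^3/c$ modulo $f(c)$, and this number is coprime to $f(c)$ by 1).

Call a point $q$ of level $k+1$ {\em regular} if $f(m_k)$ holds at $q$, that is, if $o(q)$ divides $m_k$. Let $S(q)$ be the set of primes dividing $o(q)$. For regular $q$ this is a non-empty set of points of level $k$, and
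\begin{equation}\label{eq:box}
\mbox{$f(c)$ holds at $q$}\iff\mbox{$c$ holds at every point of $S(q)$.}
\end{equation}
Every non-empty set $S$ of points of level $k$ is $S(q)$ for some regular $q$. To see this, note that $d=\prod_{p\in S}p$ is odd and greater than 1. So by Zsigmondy's theorem \cite{Zsigmondy} there is a prime $q$ with $o(q)=d$.

\smallskip\noindent 3) {\em Eliminating quantifiers.} Let $\Phi_j(y_1,\dots,y_j)$ be $\Phi$ with its first $j$ quantifiers removed. Suppose we have predicates $Y_1,\dots,Y_j$ and a list $\mathcal C$ of clauses, all of level $k$. Call a point {\em good} if all clauses in $\mathcal C$ hold there. We say that these data {\em represent} $\Phi_j$ if the truth values of $(Y_1,\dots,Y_j)$ at good points are exactly the assignments that satisfy $\Phi_j$.

We first represent $\Phi_s=\varphi$ at level 1. Put $Y_i=f(m_0/f(p_i))$. Given an assignment, let $S$ consist of one prime factor of $f(p_0)$ and one prime factor of $f(p_i)$ for each false $y_i$. By (\ref{eq:box}) the assignment occurs at any regular point $q$ with $S(q)=S$. So we can take for $\mathcal C$ the clauses of $\varphi$, written in the $Y_i$ and $\bar Y_i$.

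Now suppose that $\Phi_j$ is represented at level $k$. Let $i<j$ be such that either $Q_{i+1},\dots,Q_j$ are all existential, or $i=j-1$ and $Q_j$ is universal. At level $k+1$ take the predicates $Y_l'=f(Y_l)$, $l\le i$, and the list consisting of
\begin{itemize}
\item $f(m_k)$, and $f(c)$ for all $c\in\mathcal C$;
\item $f(Y_l)f(\bar Y_l)$ for all $l\le i$;
\item in the universal case, the negations of $f(Y_j)$ and of $f(\bar Y_j)$.
\end{itemize}
By (\ref{eq:box}) a point $q$ is good if and only if it is regular, the points of $S(q)$ are good and agree on $Y_1,\dots,Y_i$, and, in the universal case, $Y_j$ takes both values on $S(q)$. The value of $Y_l'$ at $q$ is then the common value of $Y_l$ on $S(q)$. Since every non-empty set occurs as some $S(q)$, the new data represent $\Phi_i$.

We end with a representation of $\Phi_0=\Phi$ at some level $h\le s+1$. We can take $h=2$ if all quantifiers are existential. The last step has $i=0$, so the last list consists of single predicates $A_1,\dots,A_e$. Now $\Phi$ is false if and only if there is no good point, which means that
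$$\xi=\bar A_1\cdots\bar A_e/m_h$$
is an integer.

\smallskip\noindent 4) {\em The ladder.} Let $X_0=\{p_0,\dots,p_s\}$. For $k<h$ let $X_{k+1}$ consist of $m_k^3$ and the clauses of level $k$ to which $f$ was applied. Each step lengthens the list by at most $s+3$, so the rows have polynomially many entries. Each entry of $X_{k+1}$ is a quotient of two $k$-products of polynomial length, and $\xi$ is such a quotient for $k=h$. Bring each row to a common denominator by multiplying together all its denominators.
\end{proof}

\begin{prop}\label{prop:group} From a ladder of height $h$ one can construct in polynomial time a commutator presentation $P$ of weight at most $2^{h+3}\max X_0$ with the following properties.
\begin{enumerate}
\item If the value of the ladder is an integer, then the test element is trivial in $G(P)$.
\item Otherwise the test element survives in a PTFA image of $G(P)$.
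\end{enumerate}
\end{prop}

\begin{proof} We define elements $v_k$ and $u_x$, $x\in X_k$, such that $u_x=v_k^x$. Start with $v_0=t$ and $u_x=t^x$. At stage $k\le h$ add an implicit generator $b_k=[v_k,b_k]$. For $y\in\langle b_k\rangle$ and $x\in X_k$ we then have $[u_x,y]=y^{f(x)}$. So for a $k$-product $F=f(x_1)\cdots f(x_l)$ the explicit generators
$$y_0=[v_k,b_k],\quad y_1=[u_{x_1},y_0],\quad\dots,\quad y_l=[u_{x_l},y_{l-1}]$$
end with $y_l=b_k^F$. In this way we add explicit generators $v_{k+1}=b_k^{D_k}$ and $u_x=b_k^{N_x}$ for $x\in X_{k+1}$. At stage $h$ we add $v=v_{h+1}=b_h^{D_h}$ and $u=b_h^N$. Finally we add an implicit generator $b=[v,b]$ and explicit generators
$$b'=[v,b],\qquad w=[b',ub'u^{-1}],\qquad z_n=[t,w].$$
The generators added at stage $k$ have weight at most $2^{k+1}\max X_0$, and the bound on the weight of $P$ follows. Note that $b'=b$ in $G(P)$.

(1) If $\xi=N/D_h$ is an integer, then $u=v^\xi$ and $ubu^{-1}=b^{2^\xi}$. So $w=1$ and $z_n=1$.

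(2) Let $\Gamma_0=\langle t\rangle$. Suppose the generators preceding $b_k$ have been mapped to a PTFA group $\Gamma_k$, with $v_k$ of infinite order. Let
$$B_k=\Q\Gamma_k\otimes_{\Q\langle v_k\rangle}\Q,$$
where $v_k$ acts on $\Q$ as multiplication by 2, and let $e_k=1\otimes1$. As a vector space $B_k$ has one basis vector for each left coset of $\langle v_k\rangle$. For $k\le h$ put $\Gamma_{k+1}=B_k\rtimes\Gamma_k$ and map $b_k$ to $e_k$. The relation of $b_k$ holds, $\Gamma_{k+1}$ is PTFA, and $v_{k+1}$ maps to $D_ke_k$, which has infinite order.

Now let $B=B_{h+1}$ and $e=e_{h+1}$. Let $H$ be $B\times\bigwedge^2B$ with the multiplication
$$(a,\alpha)(a',\alpha')=(a+a',\alpha+\alpha'+a\wedge a').$$
The group $H\rtimes\Gamma_{h+1}$ is PTFA. Map $b$ to $(e,0)$. The relation of $b$ holds because $(e,0)^2=(2e,0)$. The image of $w$ is $(0,2e\wedge ue)$. If $D_h$ does not divide $N$, then $u=Ne_h$ is not a power of $v=D_he_h$ in $\Gamma_{h+1}$, so $e\wedge ue\ne0$. Grade $B$ by the exponent sum of $t$. The vectors $e$ and $ue$ have degree 0, and $t$ raises degrees by 1. So $t$ does not fix $e\wedge ue$, and $z_n$ has non-trivial image.
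\end{proof}

\section{Marked disks}

For a knot $R$ we write $E_R$ for its exterior, $\mu$ for a meridian, and $M_R$ for the result of 0-surgery.

\begin{defn}\label{def:marked} A {\em marked disk} consists of a knot $R\subset S^3$, a smooth slice disk for $R$ with exterior $V$ and group $G=\pi_1(V)$, and curves $\eta_0,\dots,\eta_l$ in $E_R$, such that
\begin{enumerate}
\item $V$ is homotopy equivalent to the 2-complex of a presentation of deficiency 1, with $\mu$ corresponding to a generator;
\item $\pi_1(E_R)\to G$ is onto, and its kernel is normally generated by $\eta_1,\dots,\eta_l$;
\item $\eta_0\cup\dots\cup\eta_l$ is a trivial link in $S^3$, and $\eta_0$ has linking number zero with $R$.
\end{enumerate}
It {\em realizes} a commutator presentation $P$ if $G\cong G(P)$, with $\mu$ representing $t$ and $\eta_0$ representing $z_n$ up to conjugacy.
\end{defn}

Given a knot $J$, remove a tubular neighborhood of each $\eta_i$ and glue in a copy of $E_J$, matching the meridian of $J$ with the longitude of $\eta_i$ and the longitude of $J$ with the meridian of $\eta_i$. The result is again $S^3$, and $R$ becomes a satellite knot $R(J)$. Equivalently, we tie $J$ into the strands that pass through $\eta_i$, for $i=0,\dots,l$.

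\begin{prop}\label{prop:diagram} Every commutator presentation $P$ is realized by a marked disk for which diagrams of $R$ and $R(J)$ can be computed in time polynomial in the size and weight of $P$ and the size of a diagram of $J$.
\end{prop}

\begin{proof} We apply the standard correspondence between LOTs and ribbon disks (Howie \cite{Howie}) to the LOT of Lemma \ref{lem:lot}. Take disjoint oriented disks $\Delta_x$ in a plane, one for each vertex $x$, with $\Delta_t$ next to $\Delta_{t'}$. For each edge from $x$ to $y$ join $\partial\Delta_x$ to $\partial\Delta_y$ by a narrow band that respects the orientations and passes through the interiors of the disks as the label prescribes. The union is a ribbon disk. Let $R$ be its boundary. It has a diagram of polynomial size.

The exterior $V$ has one 0-handle, a 1-handle for each vertex and a 2-handle for each edge, and these give the LOT presentation \cite[Section 6.2]{GS}. Turned upside down, $V$ is obtained from $E_R\times[0,1]$ by attaching 2-handles along the small circles that link the bands, and then handles of higher index. Take these circles as $\eta_1,\dots,\eta_l$. Let $\eta_0$ be a small circle around two neighboring strands of $\partial\Delta_t$ and $\partial\Delta_{t'}$. It represents $t(t')^{-1}=z_n$. The $\eta_i$ bound disjoint small disks, each meeting $R$ in two points. So a diagram of $R(J)$ is obtained by inserting $l+1$ copies of the untwisted 2-cable of $J$.
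\end{proof}

The weight can be exponential in the size. To avoid it we use {\em surgery diagrams}: link diagrams with one distinguished component, and with framings on the other components such that surgery on them gives $S^3$.

\begin{prop}\label{prop:surgery} Every commutator presentation $P$ is realized by a marked disk for which surgery diagrams of $R$ and $R(J)$ can be computed in time polynomial in the size of $P$ and of a diagram of $J$.
\end{prop}

\begin{proof} We draw a Kirby diagram. Take a trivial link of dotted circles $t,z_1,\dots,z_n$ that run as vertical strands through a box $\Sigma\times[0,2n+1]$, where $\Sigma$ is a disk. For each $j$ choose a based loop in $\Sigma$ that spells $r_j$ around the strands. Its graph is a monotone arc in the slab $\Sigma\times[2j-1,2j]$. Close this arc up along the boundary of the slab to a knot $h_j$, and give $h_j$ framing 0. Let $V$ be the resulting 4-manifold. It is homotopy equivalent to the 2-complex of $P$. Let $\eta_0$ be a small meridian of $z_n$, and let $\eta_1,\dots,\eta_l$ be small meridians of those $h_j$ for which $z_j$ is implicit. The curve $\eta_0$ represents the commutator $z_n$, so it is null-homologous in $V$.

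We claim that erasing the dotted circle $t$ leaves a diagram of $B^4$, in whose boundary the $\eta_i$ form a trivial link with the framing 0 of the diagram as Seifert framing. We treat $j=1,\dots,n$ in turn. Suppose that $t$ and the pairs $z_i,h_i$ with $i<j$ and $z_i$ explicit have been erased. This erases all letters of $a_j$, so $r_j$ reduces to $z_j^{-1}$. A homotopy of based loops gives an isotopy of their graphs. Hence $h_j$ is isotopic, inside its slab, to a 0-framed meridian of $z_j$. If $z_j$ is implicit we leave the pair in place. If $z_j$ is explicit we cancel the pair. Sliding the other curves off $z_j$ over a 0-framed meridian amounts to erasing $z_j$ and $h_j$. At the end we have a split union of the unknot $\eta_0$ and of Hopf links $z_j\cup h_j$, each with a meridian of $h_j$. The Hopf links cancel, and each of these meridians becomes a 0-framed unknot. This proves the claim.

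So the circle $t$ is a knot $R$ in $S^3$, and $V$ is the exterior of a smooth slice disk for it. It remains to check condition (2) of Definition \ref{def:marked}. Turning $V$ upside down shows that $\pi_1(E_R)\to G$ is onto, with kernel normally generated by the meridians of all the $h_j$ and the longitude of $t$. The longitude of a dotted circle is a product of conjugates of meridians of the $h_j$ and their inverses, with one factor for each occurrence of its letter in $r_j$. So the longitude of $t$ is redundant. The longitude of $z_i$ is trivial in $\pi_1(E_R)$. An explicit $z_i$ occurs once in $r_i$, and otherwise only in relators $r_j$ with $j>i$. So the meridian of $h_i$ lies in the normal closure of the meridians of the later $h_j$. By downward induction $\eta_1,\dots,\eta_l$ suffice.

Replacing the dots on the $z_j$ by framings 0 gives a surgery diagram of $R$. For $R(J)$ we tie a local copy of $J$ into $z_n$ and into each $h_j$ with $z_j$ implicit, keeping the framings 0.
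\end{proof}

\section{The question of sliceness}

Fix a marked disk and a knot $J$, and let $K=R(J)$. There is a degree one map $E_J\to S^1\times D^2$ that is a homeomorphism on the boundary and an isomorphism on homology. Using it on each copy of $E_J$ we get a degree one map $\theta\colon M_K\to M_R$ that takes $E_K$ to $E_R$. We also write $\eta_i$ for the longitude of $\eta_i$, which lies in $E_K$ and is a meridian of the $i$-th copy of $J$.

We need two known results. The first is the case of \cite[Theorem 1.5]{CFT} in which the string link is a split union of knotted arcs, so that all its Milnor invariants vanish.

\begin{thm}[Cochran--Friedl--Teichner]\label{thm:CFT} If all the $\eta_i$ are null-homotopic in $V$, then $R(J)$ is slice for every knot $J$.
\end{thm}

The second concerns the von Neumann invariant $\rho(M,\phi)\in\mathbb R$ of a closed oriented 3-manifold $M$ and a homomorphism $\phi\colon\pi_1(M)\to\Gamma$. Let $\rho_0(J)$ be the average of the Levine--Tristram signatures of $J$ over the unit circle. It is additive under connected sum, and its absolute value for a trefoil is $4/3$.

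\begin{thm}[Cochran--Orr--Teichner, Cochran--Harvey--Leidy, Cha]\label{thm:rho} Let $\Gamma$ be PTFA.
\begin{enumerate}
\item If $\phi\colon\pi_1(M_K)\to\Gamma$ extends over the exterior of a locally flat slice disk for $K$, then $\rho(M_K,\phi)=0$ \cite[Theorem 4.2]{COT}.
\item If $\phi$ has abelian image on each copy of $\pi_1(E_J)$, then $\phi=\phi_R\circ\theta_*$ for some $\phi_R$, and
$$\rho(M_K,\phi)=\rho(M_R,\phi_R)+\nu\,\rho_0(J),$$
where $\nu$ is the number of indices $i$ with $\phi(\eta_i)\ne1$ \cite[Lemma 2.3]{CHL}.
\item If $M$ has a simplicial triangulation with $\tau$ tetrahedra, then $|\rho(M,\phi)|\le363090\,\tau$ for every $\phi$ \cite[Theorem 1.4]{Cha}.
\end{enumerate}
\end{thm}

Suppose now that $K$ is slice, and let $W$ be the exterior of a locally flat slice disk. Let $\Gamma$ be PTFA. Suppose we have homomorphisms $\pi_1(W)\to\Gamma$ and $G\to\Gamma$ that induce the same homomorphism on $\pi_1(M_K)$, that send $\mu$ to an element of infinite order, and that are trivial on each copy of $\pi_1(E_J)$. Put $\Lambda=\Q\Gamma$. Then $\theta$ induces isomorphisms on the homology and cohomology of the knot exteriors and of the surgered manifolds, with coefficients in any $\Lambda$-module. Since $\theta$ has degree one, these respect Poincar\'e duality. We therefore write $E$ for both exteriors and $M=E\cup U$ for both surgered manifolds. Here $U$ is the surgery solid torus, whose core is isotopic to $\mu$. For $Y=V$ or $W$ put
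$$P_Y=\ker\big(H_1(E;\Lambda)\to H_1(Y;\Lambda)\big).$$
The next lemma is a variant of the isotropy arguments in \cite{COT} and \cite{CHL}. The point is that $\Lambda$ is not localized.

\begin{lemma}\label{lem:maximal} If $P_V\subseteq P_W$, then $P_V=P_W$.
\end{lemma}

\begin{proof} The ring $\Lambda$ is an Ore domain. Let $\K$ be its skew field of fractions. The pairs $(V,U)$, $(W,U)$ and $(E,\mu)$ are rationally acyclic, so they are acyclic over $\K$ by \cite[Proposition 2.10]{COT}. The module $H_1(M,U;\Lambda)$ is a quotient of $H_1(E,\mu;\Lambda)$, so $H^1(M,U;\K)=0$ as well. Hence the Bockstein homomorphism
$$\beta\colon H^1(Y,U;\K/\Lambda)\to H^2(Y,U;\Lambda)$$
is injective for $Y=M$ and bijective for $Y=W$. For $Y=M,V,W$ we have $H_0(Y,U;\Lambda)=0$, and therefore
$$H^1(Y,U;\K/\Lambda)=\mathrm{Hom}_\Lambda(H_1(Y,U;\Lambda),\K/\Lambda).$$
For $Y=V,W$, Poincar\'e duality identifies the restriction map
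$$H^2(Y,U;\Lambda)\to H^2(M,U;\Lambda)=H^2(E,\partial E;\Lambda)$$
with the boundary map $H_2(Y,E;\Lambda)\to H_1(E;\Lambda)$, up to sign. So its image is identified with $P_Y$.

Let $x\in H_1(E;\Lambda)$ and $x\notin P_V$. Since $\mu$ has infinite order, $H_1(U;\Lambda)=0$, and $x$ has non-zero image in $H_1(V,U;\Lambda)$. By condition (1) of Definition \ref{def:marked} this module is the cokernel of a square matrix $\partial$ over $\Lambda$, and $\partial$ is invertible over $\K$. The map $y\mapsto\partial^{-1}y$ embeds the cokernel in a direct sum of copies of $\K/\Lambda$. So there is a class $\alpha\in H^1(V,U;\K/\Lambda)$ with $\alpha(x)\ne0$.

The restriction of $\beta\alpha$ to $(M,U)$ corresponds to an element of $P_V\subseteq P_W$. So it is also the restriction of $\beta\alpha'$ for some $\alpha'\in H^1(W,U;\K/\Lambda)$. Since $\beta$ is injective for $M$, the classes $\alpha$ and $\alpha'$ agree on $(M,U)$. Thus $\alpha'(x)=\alpha(x)\ne0$, and $x\notin P_W$.
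\end{proof}

\begin{thm}\label{thm:slice} Consider a marked disk, and suppose that $M_R$ has a simplicial triangulation with $\tau$ tetrahedra. Let $J$ be the connected sum of $363090\,\tau$ right-handed trefoils, and let $K=R(J)$.
\begin{enumerate}
\item If $\eta_0$ is trivial in $G$, then $K$ is slice.
\item If $K$ is slice, then $\eta_0\in G^{(k)}$ for all $k$.
\end{enumerate}
\end{thm}

\begin{proof} Part (1) follows from Theorem \ref{thm:CFT}. For (2) let $W$ be the exterior of a slice disk for $K$, and put $\pi=\pi_1(W)$ and $\Gamma_k=\pi/\pi^{(k)}$. We prove the following statements by induction on $k\ge1$.
\begin{enumerate}
\item[(a$_k$)] The curves $\eta_0,\dots,\eta_l$ lie in $\pi^{(k)}$.
\item[(b$_k$)] The map $\pi_1(E_K)\to\Gamma_k$ factors as $\pi_1(E_K)\to\pi_1(E_R)\to G\stackrel{\psi_k}{\to}\Gamma_k$, and $\ker\psi_k=G^{(k)}$.
\end{enumerate}
Together they give $\eta_0\in G^{(k)}$. For $k=1$ they hold because $\Gamma_1=\Z$ and the $\eta_i$ have linking number zero with the knot.

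Assume (a$_k$) and (b$_k$). The $i$-th copy of $\pi_1(E_J)$ is normally generated by $\eta_i$. So it maps into $\pi^{(k)}$, and its image in $\Gamma_{k+1}$ is abelian. Apply Theorem \ref{thm:rho} to $\phi\colon\pi_1(M_K)\to\Gamma_{k+1}$. We get
$$\nu\cdot\tfrac43\cdot363090\,\tau=|\rho(M_R,\phi_R)|\le363090\,\tau.$$
So $\nu=0$, which is (a$_{k+1}$). In particular $\phi_R$ kills $\eta_1,\dots,\eta_l$ and induces a homomorphism $\psi_{k+1}\colon G\to\Gamma_{k+1}$. Its kernel contains $G^{(k+1)}$ and is contained in $\ker\psi_k=G^{(k)}$.

Now use the coefficients $\Lambda=\Q\Gamma_k$. We are in the situation of Lemma \ref{lem:maximal}. Attaching 2-cells to $E_R$ along $\eta_1,\dots,\eta_l$ gives a space with fundamental group $G$. So $P_V$ is generated by the lifts of these curves. They vanish in $H_1(W;\Lambda)=H_1(\pi^{(k)};\Q)$ by (a$_{k+1}$). Thus $P_V\subseteq P_W$, and the lemma gives $P_V=P_W$.

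Let $g\in\ker\psi_{k+1}$, and represent $g$ by a loop $\gamma$ in $E_K$. Then $\gamma\in\pi^{(k+1)}$, so a lift of $\gamma$ represents an element of $P_W=P_V$. By (b$_k$) the module $H_1(V;\Lambda)$ is a direct sum of copies of $H_1(G^{(k)};\Q)$, and the lift represents the class of $g$ in one of them. So this class is zero, which means $g\in G^{(k+1)}$. This proves (b$_{k+1}$).
\end{proof}

\begin{remark} Statement (b$_k$) says that $G/G^{(k)}$ embeds in $\pi/\pi^{(k)}$ for every slice disk of $K$. This resembles the injectivity theorem of Cochran and Harvey \cite{CH}, although here we have no homomorphism from $G$ to $\pi$.
\end{remark}

\section{Last words about complexity}

A {\em triangulated knot} is a simplicial triangulation of $S^3$ together with a simple closed curve in its 1-skeleton. Hardness refers to polynomial time many-one reductions.

\begin{thm}\label{thm:main} Deciding whether a knot is topologically slice is
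\begin{enumerate}
\item PSPACE-hard for triangulated knots and for surgery diagrams;
\item coNP-hard for knot diagrams.
\end{enumerate}
Both statements hold for knots with Alexander polynomial $2t^2-5t+2$.
\end{thm}

\begin{proof} A framed link diagram whose framings are polynomially bounded can be turned in polynomial time into a triangulation of the surgered manifold, with any unframed component in the 1-skeleton. For this one triangulates the link exterior so that meridians and framing curves are edge paths (compare \cite{HLP}) and fills in solid tori.

Given a formula $\Phi$, construct the ladder of Proposition \ref{prop:ladder} and the presentation $P$ of Proposition \ref{prop:group}. If $\Phi$ is false, the test element is trivial. If $\Phi$ is true, it lies outside some $G(P)^{(k)}$. Realize $P$ by a marked disk, triangulate $M_R$, and form $K=R(J)$ as in Theorem \ref{thm:slice}. Then $K$ is slice if and only if $\Phi$ is false.

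For (1) we use the marked disk of Proposition \ref{prop:surgery}. Then $\tau$ and the diagram of $J$ are of polynomial size, and we obtain a surgery diagram and a triangulation of $K$ in polynomial time. Since PSPACE is closed under complements, (1) follows.

For (2) we take only existential formulas. The ladder has height 2, so $P$ has polynomial weight. Proposition \ref{prop:diagram} now gives a diagram of $K$ in polynomial time, and we have reduced unsatisfiability to sliceness.

It remains to compute the Alexander polynomial. The Alexander module of $G(P)$ is presented by the matrix of Fox derivatives $\partial r_i/\partial z_j$, evaluated at $z_1=\dots=z_n=1$. This matrix is triangular. The diagonal entry is $-1$ for an explicit generator, and it is the image of $a_j-2$ for an implicit one. The latter is $t-2$ for $b_0$ and $-1$ for the other implicit generators. So $H_1(V;\Z[t^{\pm1}])$ has order $t-2$, and $H_2(V;\Z[t^{\pm1}])=0$. By the duality argument of Fox and Milnor \cite{FoxMilnor} the polynomial of $R$ is $(t-2)(t^{-1}-2)$ up to units. The knot $K$ has the same polynomial, because the $\eta_i$ have linking number zero with $R$.
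\end{proof}

\begin{cor} Topological sliceness of knot diagrams is not in NP unless NP $=$ coNP. Topological sliceness of triangulated knots is in neither NP nor coNP unless NP $=$ PSPACE. The hardness statements of Theorem \ref{thm:main} also hold for deciding topological concordance and for computing the topological 4-genus.
\end{cor}

\begin{proof} If a coNP-hard problem lies in NP, then NP $=$ coNP. If a PSPACE-hard problem lies in NP or coNP, then NP $=$ PSPACE. Finally, a knot is slice if and only if it is concordant to the unknot, and if and only if its 4-genus is zero.
\end{proof}

\begin{remark} The weight of $P$ doubles with each row of the ladder, so our diagrams for general quantified formulas are exponentially large. We do not know if sliceness of knot diagrams is PSPACE-hard. We also do not know if the slice knots that we construct are smoothly slice, because Theorem \ref{thm:CFT} rests on Freedman's disk embedding theorem.
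\end{remark}

\end{document}
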